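# Compactness of isospectral sets of domains in three-dimensional space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any set of smooth bounded domains of $\mathbb R^3$ with connected boundary and a common Dirichlet spectrum is precompact in the $C^\infty$ topology. This extends the planar theorem of Melrose and Osgood–Phillips–Sarnak to dimension three. No bound on curvature, thickness or genus is assumed. For arbitrary boundaries, we show that compactness can fail only if a spherical boundary component shrinks to a point.

The proof rests on a formula for the constant term of a regularized trace that remains valid when the curvature of the boundary concentrates.

## 1 Introduction

The Dirichlet spectrum of a domain need not determine it [Ka, GWW], and so one asks how large a set of isospectral domains can be. In the plane, Melrose [Me] deduced from the heat invariants that the curvature of the boundary and all its derivatives are bounded on such a set. Osgood, Phillips and Sarnak [OPS1, OPS2] then used the determinant of the Laplacian to prevent pinching, and obtained compactness. For closed manifolds of higher dimension there are compactness theorems within a conformal class (Chang–Yang [CY]) or under additional geometric bounds (Anderson [An], Brooks–Perry–Petersen [BPP]). For domains of $\mathbb R^3$ the question has, to our knowledge, remained open.

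Both halves of the planar proof break down in space. The first heat invariant quadratic in the second fundamental form $A$ controls $\int|A|^2$, which is now invariant under dilations. It therefore allows a bump or a handle to shrink to a point, and the higher invariants have no evident sign on such a feature. The conformal formula for the determinant is not available either.

On the other hand, surfaces with small $\int|A|^2$ are well understood, through the work of Simon [Si], Toro [To], Müller–Šverák [MŠ] and Hélein [He]. We use this theory to compute a regularized trace at a length scale $s$, without assuming that the boundary is regular at that scale. As $s\to0$, the constant term of this trace tends to the heat invariant just mentioned, at a rate fixed by the spectrum. We show that a feature much smaller than $s$ contributes nothing to the constant term. By the Gauss–Bonnet formula, however, it contributes a positive amount to the heat invariant. Such features therefore cannot occur. Pinching is excluded because it makes the same term tend to $+\infty$.

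The main result is Theorem 7.1: *an isospectral set of smooth domains of $\mathbb R^3$ is precompact if and only if the diameters of their spherical boundary components are bounded below. In particular it is always precompact if the boundaries are connected.* We do not decide whether shrinking spherical cavities can actually occur in an isospectral set.

Section 2 fixes the definitions and states the results that we quote. Section 3 contains the geometry, and Section 4 introduces the localized trace. Section 5 computes this trace where the boundary is almost flat. Thin parts and concentration points are treated in Section 6, and the main theorem is derived in Section 7.

## 2 Isospectral domains

### 2.1 Definition

A *domain* is a bounded connected open set $\Omega\subset\mathbb R^3$ that is the interior of a smooth compact manifold with boundary $\Sigma$. We write $n$ for the inner unit normal, $A=-\nabla^\Sigma n$ for the second fundamental form, $H$ for the sum and $K$ for the product of the principal curvatures, and $d_\Sigma$ for the intrinsic distance. The Laplacian of an open set always carries the Dirichlet condition.

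**Definition 2.1.** A set of domains is *precompact* if every sequence in it has a subsequence $\Omega_j$ with the following property. After translations, there are a compact manifold with boundary $X$ and diffeomorphisms $\Phi_j:X\to\overline{\Omega_j}$ that converge in $C^\infty(X,\mathbb R^3)$ to an immersion which is injective on the interior of $X$.

As in the plane, the limit may touch itself from the outside.

### 2.2 Known results

* **Heat invariants** [BG, Gi]. One has $\operatorname{tr}e^{t\Delta}\sim\sum_{k\ge0}a_kt^{(k-3)/2}$. The coefficients $a_0,a_1,a_2$ are non-zero multiples of $|\Omega|$, $|\Sigma|$ and $\int_\Sigma H$, and
$$1536\pi\,a_3=\int_\Sigma(10|A|^2-7H^2)=\int_\Sigma(3|A|^2-14K)=\int_\Sigma(3H^2-20K).\tag{1}$$
On any compact flat 3-manifold with boundary, $a_k$ ($k\geq1$) is the boundary integral of a universal combination of complete contractions of $\nabla^{i_1}A\otimes\dots\otimes\nabla^{i_r}A$, with $r+\sum i_l=k-1$.

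* **Leading terms in the plane** [Me]. For a plane domain with boundary curvature $\varkappa$, the part quadratic in $\varkappa$ of the coefficient of $t^{k+1/2}$ is a non-zero multiple of $\int(\varkappa^{(k)})^2$.

* **Area and diameter** [Si]. A closed surface satisfies $|\Sigma\cap B(x,\rho)|\le C\rho^2\int H^2$. If it is connected, then $(\operatorname{diam}\Sigma)^2\le C|\Sigma|\int H^2$.

* **Sobolev inequality** [MiS]. On a closed surface, $\|u\|_{L^2}\le C\int(|\nabla u|+|Hu|)$.

* **Conformal factor** [MŠ, He, KL]. On a smooth compact disc in $\mathbb R^3$ with $\int|A|^2$ below an absolute constant, the equation $-\Delta_\Sigma u=K$ has a solution with $\|u\|_\infty+\|\nabla u\|_2\le C\int|A|^2$.

* **Wente's inequality** [We, He]. On a plane disc, if $a$ has compact support, then $|\int a\,db\wedge dc|\le C\|\nabla a\|_2\|\nabla b\|_2\|\nabla c\|_2$.

Let $\mathcal D(W)$ be the class of domains with $\int_\Sigma|A|^2\le W$. It is invariant under dilations. In Sections 3 to 6 all domains belong to $\mathcal D(W)$, and constants may depend on $W$. In particular
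$$|\Sigma\cap B(x,\rho)|\le C\rho^2.\tag{2}$$
The *energy* of a set $Y\subset\mathbb R^3$ is $\int_{\Sigma\cap Y}|A|^2$.

## 3 Geometry of the boundary

### 3.1 A Gauss–Bonnet inequality

**Lemma 3.1.** *Let $r(x)=|x-p|$, and let $\varepsilon^2$ be the energy of $\{\rho<r<2\rho\}$. There is a regular value $\sigma\in(\rho,2\rho)$ of $r|_\Sigma$ such that every union $M$ of components of $\Sigma\cap\{r\le\sigma\}$ satisfies*
$$\int_MK+2\pi(\ell-\chi(M))\le C\varepsilon,$$
*where $\ell$ is the number of boundary curves of $M$.*

*Proof.* Let $\tau$ be the unit tangent of $\partial M$. The geodesic curvature is
$$k_g=\frac{1+A(\tau,\tau)\,n\cdot(x-p)}{r\,|\nabla^\Sigma r|}\ge-\frac{|A|}{|\nabla^\Sigma r|}.$$
The curvature of $\partial M$ in space is therefore at most $|k_g|+|A|\le k_g+3|A|/|\nabla^\Sigma r|$. By Fenchel's theorem its integral is at least $2\pi\ell$. The Gauss–Bonnet formula then bounds the left side of the statement by $3\int_{\Sigma\cap\{r=\sigma\}}|A|/|\nabla^\Sigma r|$. By the coarea formula and (2), the mean of this quantity over $\sigma\in(\rho,2\rho)$ is at most $C\varepsilon$. ∎

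### 3.2 Charts

Small energy does not make $\Sigma$ a graph. It does give ambient charts in which the Euclidean metric is uniformly close to the identity. We construct them with the classical extension by mollification of Beurling and Ahlfors; compare [Se].

Write points of $\mathbb R^3$ as $(z,h)\in\mathbb R^2\times\mathbb R$. Fix a smooth radial function $\eta\ge0$ on $\mathbb R^2$, with integral 1 and support in the unit disc.

**Lemma 3.2.** *There is $\varepsilon_0>0$ with the following property. Let $x\in\Sigma$, and suppose that $B(x,20\rho)$ has energy at most $\varepsilon^2\le\varepsilon_0^2$. Then there is a smooth map $F:\{|z|<8\rho\}\to\Sigma$ with $F(0)=x$ and induced metric $e^{2u}|dz|^2$, such that*
$$\|u\|_\infty+\|\nabla u\|_2\le C\varepsilon^2,\qquad\|\nabla^2F\|_2\le C\varepsilon.$$
*Writing $n$ for $n\circ F$, the map*
$$\Psi(z,h)=\int\eta(\zeta)\,\big[F(z+h\zeta)+h\,n(z+h\zeta)\big]\,d\zeta\tag{3}$$
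*is a 2-bilipschitz embedding of $B(0,\rho)$ whose image contains $B(x,\rho/2)$. On $B(0,\rho)$ it satisfies*
$$\operatorname{dist}(\nabla\Psi,SO(3))\le C\varepsilon,\qquad\|\nabla^2\Psi\|_2\le C\varepsilon\rho^{1/2}.$$

*Proof.* Apply Lemma 3.1 with $p=x$ and $\sigma\in(10\rho,20\rho)$ to the component $M$ through $x$. A closed surface has energy at least $8\pi$, so $\ell\ge1$. For small $\varepsilon$ we get $\chi(M)\ge\ell$, so $M$ is a disc.

Let $u$ be the function provided by §2.2. Multiplying the metric of $M$ by $e^{-2u}$ makes it flat. Let $F$ be the exponential map of this flat metric at $x$, oriented so that the frame $\mathcal R=(\partial_1F,\partial_2F,n)$ is positive. The Gauss–Weingarten equations give $\|\nabla\mathcal R\|_2\le C\varepsilon$.

Differentiate (3), and integrate by parts in the terms containing $h\nabla n$. This gives
$$\nabla\Psi(z,h)=\int\mathcal L(\zeta)\,\mathcal R(z+h\zeta)\,d\zeta,$$
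where $\mathcal L$ is a smooth operator-valued kernel, supported in the unit disc, whose integral is the identity. The bound on $\nabla^2\Psi$ follows.

By Poincaré's inequality, the mean oscillation of $\mathcal R$ on any disc is at most $C\varepsilon$. Moreover $\mathcal R$ is everywhere within $C\varepsilon^2$ of $SO(3)$. Hence $\nabla\Psi$ is within $C\varepsilon$ of $SO(3)$ on $B(0,4\rho)$. Lifting segments gives a 2-Lipschitz right inverse of $\Psi$ on $B(x,2\rho)$, and by connectedness it inverts $\Psi$ on $B(0,\rho)$. ∎

### 3.3 Sheets and chords

Call a ball $B=B(y,\rho)$ *good* if $B(y,3000\rho)$ has energy at most $\varepsilon_0^2$. Each $x\in\Sigma\cap B$ then has a chart $\Psi$ of radius $100\rho$, whose image contains $B$. We call
$$S=B\cap\Psi(\{h=0\}),\qquad S^+=B\cap\Psi(\{h>0\})$$
the *sheet* through $x$ and its *inner side*.

Two points of $\Sigma\cap B$ lie on the same sheet exactly when their intrinsic distance is at most $10\rho$. Thus the sheets partition $\Sigma\cap B$, and by (2) there are at most $C$ of them. Near each point of $S$, the sets $\Omega$ and $S^+$ coincide.

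A *chord* is a segment with endpoints on $\Sigma$ and interior in $\Omega$.

**Definition 3.3.** The *thin set* $\mathcal N(\rho)$ is the open set of points $y$ such that $B(y,\rho)$ contains a chord whose endpoints satisfy $d_\Sigma>10\rho$.

**Lemma 3.4.** *If $B=B(y,\rho)$ is good and meets $\Sigma$, and if $y\notin\mathcal N(\rho)$, then $\Omega\cap B$ is the disjoint union of the inner sides of the sheets.*

*Proof.* Suppose that $S^+$ contains a point of $\Sigma$. Follow a segment from this point towards a point of $S$, until it first meets $S$. Its last portion is a chord joining two different sheets, which is excluded. So $S^+$ misses $\Sigma$.

Every point of $S^+$ is joined to $S$ by a segment in $S^+$. Hence $S^+$ is a union of components of $\Omega\cap B$, none of which is adjacent to another sheet. Conversely, every point of $\Omega\cap B$ is joined to some sheet by a segment in $\Omega\cap B$. ∎

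## 4 The localized trace

### 4.1 Definition

Fix a smooth radial function $\kappa$ on $\mathbb R^3$ with integral 1, positive in the open unit ball and zero outside. We also write $\kappa(r)$ for its value at radius $|r|$. Define $\phi$ by $\hat\kappa(\xi)=\phi(|\xi|)$. Then $\phi$ is an even Schwartz function, $\phi(0)=1$, and $\operatorname{supp}\hat\phi\subset[-1,1]$.

For an open set $U$, let $p_U$ be the kernel of $\phi(\sqrt{-\Delta_U})$, and put
$$D_U(y)=\int_U\kappa(x-y)\,\big(p_U(x,x)-\kappa(0)\big)\,dx.$$
By finite propagation speed, $D_U(y)$ depends only on $U\cap B(y,2)$. Also $|D_U|\le C$. Indeed $|\phi(\lambda)|\le C(1+\lambda^2)^{-2}$, and the kernel of $(1-\Delta_U)^{-2}$ is dominated by the bounded kernel of the free operator.

### 4.2 Dependence on the metric

Let $Q=(-20,20)^2\times(0,20)$. For a measurable metric $g$ on $Q$ uniformly close to $I$, and for $\chi\in L^\infty(Q)$, set
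$$T(g,\chi)=\operatorname{tr}\big(\chi\,\phi(\sqrt{-\Delta_g})\big).$$
Denote by $T'(\gamma,\chi)$ and $T''(\gamma,\chi)$ its first two derivatives at $g=I$ in the direction $\gamma$.

**Lemma 4.1.** *The function $T$ is smooth for the $L^\infty$ norms, and $|T'(\gamma,\chi)|\le C\|\gamma\|_2\|\chi\|_\infty$. If $\gamma_j\to\gamma$ boundedly and in measure, then $T''(\gamma_j,\chi)\to T''(\gamma,\chi)$.*

*Proof.* Put $\varrho=\sqrt{\det g}$, $a=\varrho g^{-1}$ and $J=(1-\Delta_Q)^{-1/2}$. Transported unitarily to $L^2(dx)$, the resolvent $(1-\Delta_g)^{-1}$ becomes
$$R_g=\varrho^{1/2}J\,\big[1+J(\varrho-1)J+(\nabla J)^*(a-I)\nabla J\big]^{-1}J\varrho^{1/2}.$$
Here $\nabla J$ is bounded and $J$ lies in the Schatten class $S_4$. So $g\mapsto R_g$ is analytic with values in $S_2$.

We have $\phi(\sqrt{-\Delta_g})=R_g^4\,\psi(R_g)\,R_g^4$ for some $\psi\in C_c^\infty(\mathbb R)$. By Fourier inversion and Duhamel's formula, $\psi$ acts smoothly on bounded self-adjoint operators. Hence $\phi(\sqrt{-\Delta_g})$ is smooth in $g$ with values in the trace class.

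Let $R=R_I$, and let $R'$ and $R''$ be the derivatives of $R_g$ in the direction $\gamma$. Expansion in sines shows that $R^2$ maps $L^2$ into $W^{1,\infty}$. Therefore
$$\|R'R^2\|=\|R^2R'\|\le C\|\gamma\|_2.$$
In every term of the first derivative of $R_g^4\psi(R_g)R_g^4$, the operator $R'$ stands between two functions of $R$, one of which contains the factor $R^4$. As $R^2$ is of trace class, the bound on $T'$ follows.

Finally, multiplication by $\gamma_j$ converges strongly, together with its adjoint. Every term of $R'$ and $R''$ contains two factors $J$, so these derivatives converge in $S_2$. The chain rule gives the last assertion. ∎

### 4.3 Removing the area and mean curvature terms

Let $b\in C_c^\infty(\mathbb R^2\times\mathbb R)$ be radial in its first variable, and let $q$ be a function on $\Sigma$. With $^\top$ denoting the tangential part, define
$$[b;q](y)=\int_\Sigma b\big((y-x)^\top,\ (y-x)\cdot n(x)\big)\,q(x)\,dS(x).$$
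Then $\int[b;q]\,dy=(\int b)\int_\Sigma q$.

**Lemma 4.2.** *There are kernels $b_0,b_1$, supported in $B(0,3)$, such that the remainder*
$$e_\Omega=D_\Omega-[b_0;1]-[b_1;H]$$
*vanishes at every half-space, together with its first variation under smooth deformations.*

*Proof.* Let $d(h)$ be the value of $D$ at $(0,h)$ for the half-space $\{h>0\}$, and put $b_0(z,h)=\eta(z)d(h)$. Then $D-[b_0;1]$ vanishes for all half-spaces.

Deform $\{h>0\}$ by $\mathrm{id}+v$ and pull back the Euclidean metric. By Lemma 4.1, $(D-[b_0;1])(y)$ is a smooth function of $y$ and of small $v\in C^2$. Its derivative at $v=0$ vanishes on fields tangent to the plane, since their flows preserve the half-space. At $y=(0,h)$, this derivative is therefore a distribution $w_h$ applied to $f=v_3|_{\{h=0\}}$.

The distribution $w_h$ is radial, is supported in $|z|\le2$, vanishes for $|h|>2$, and annihilates constants. By horizontal translation invariance, its derivatives in $(z,h)$ are obtained by differentiating in $y$. They are thus all distributions of order at most 2, so $w_h(z)$ is smooth in $(z,h)$.

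Let $b_1(\cdot,h)$ be the logarithmic potential of $w_h$, so that $\Delta_zb_1=w_h$. By Newton's theorem it vanishes for $|z|\geq2$. The first variation of $H$ is $\Delta f$, so the first variation of $[b_1;H]$ is $\int w_hf$, as required. ∎

The value $e_\Omega(y)$ depends only on $\Omega\cap B(y,3)$, and (2) gives $|e_\Omega|\le C$. For $s>0$ we define
$$\Theta_\Omega(s)=\int e_{\Omega/s}=\operatorname{tr}\phi(s\sqrt{-\Delta_\Omega})-\frac{\kappa(0)|\Omega|}{s^3}-\frac{(\int b_0)|\Sigma|}{s^2}-\frac{\int b_1}{s}\int_\Sigma H.\tag{4}$$
By §2.2, *the function $\Theta_\Omega$ is determined by the spectrum.*

### 4.4 Flat limits

For the slab $\{0<h<w\}$ the remainder is a function $e_w(h)$. We allow $w=0$ by setting $e_0(h)=-d(h)-d(-h)$. The method of images gives
$$p(x,x)=\sum_{m\in\mathbb Z}\big(\kappa(2mw)-\kappa(2x_3-2mw)\big).$$
Consequently $e_w=0$ for $w\ge\frac12$, and $e_w$ is always supported in $[-2,2]$. Moreover
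$$I(w):=\int e_w\,dh=2w\sum_{m\ge1}\kappa(2mw)\ge0,\qquad I(0)=\int_0^\infty\kappa(r)\,dr.\tag{5}$$
The function $I$ is continuous and positive on $[0,\frac14]$.

**Lemma 4.3.** *Let $\Omega_j\in\mathcal D(W)$ and $p\in\mathbb R^3$. Suppose that the energy of every compact subset of $\mathbb R^3\setminus\{p\}$ tends to 0. Along a subsequence, and in suitable coordinates, there is a list of at most $C$ slabs $\{h_i\le h\le h_i+w_i\}$, with $0\le w_i<\infty$, such that:*

*(a) $e_{\Omega_j}(z,h)\to\sum_ie_{w_i}(h-h_i)$ locally uniformly;*

*(b) if the list is not empty, then $|\mathcal N_j(\rho)|\to\infty$ for some $\rho$.*

*If the energy also tends to 0 near $p$, then in addition, for every $\rho$:*

*(c) a point at distance $<\rho$ from both faces of one slab lies in $\mathcal N_j(\rho)$ for large $j$. Conversely, any accumulation point of a sequence $y_j\in\mathcal N_j(\rho)$ is at distance $\le\rho$ from both faces of one slab.*

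*Proof.* Away from $p$, the charts of Lemma 3.2 subconverge uniformly to rigid motions, and the normals and area elements converge in $L^1$. The oriented surfaces $\Sigma_j$ therefore converge locally to finite sums of pieces of oriented planes. The multiplicity of a given oriented plane is locally constant on that plane minus $p$, hence constant. By (2), there are at most $C$ planes and no area concentrates at $p$.

Sheets are disjoint and separate their charts, so the planes cannot cross. We may thus take them horizontal. Consider a large ball that meets all the planes and is far enough from $p$ to be good. In it the sheets lie one above another, and $\Omega_j$ fills every other gap between them. The limits of these gaps form a set $\Omega_\infty$ made of horizontal open layers, some possibly of zero width. The layers of finite width make up our list.

In a good ball, a chord joins two different sheets exactly when it crosses one of the gaps of $\Omega_j$ lying between two sheets. Any vertical segment passing through such a gap contains such a chord. This proves (c). The first half of (c) holds far from $p$ in every case, and this proves (b).

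For (a), fix a ball $B$ and put $U_j=\Omega_j\cap B$ and $U=\Omega_\infty\cap B$. We check the usual two conditions for spectral convergence; compare [RT].

First, $C_c^\infty(U\setminus\{p\})$ is dense in $H^1_0(U)$, and each of its elements is supported in $U_j$ for large $j$.

Second, let $u$ be a weak $H^1$ limit of functions $u_j\in H^1_0(U_j)$. Then $u$ vanishes outside $\overline U$. Away from $p$, every vertical line meets $\Sigma_j$ at distance $o(1)$ from each limit plane. So $u$ has zero trace on these planes, and $u\in H^1_0(U)$.

Together with Rellich's theorem, these conditions give norm convergence of the resolvents on $L^2(B)$. The eigenvalues of $U_j$ are bounded below by those of $B$, so $\phi(\sqrt{-\Delta_{U_j}})$ converges in trace norm. Hence $D_{\Omega_j}\to D_{\Omega_\infty}$ locally uniformly.

The term $[b_0;1]$ converges to the sum of the contributions of the planes. The term $[b_1;H]$ tends to 0, because $\int_{\Sigma_j\cap B}|H|\to0$ by (2). Layers of infinite width have zero remainder, and (a) follows. ∎

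## 5 Non-singular estimates

### 5.1 Expansion to second order

Let $\Psi$ be a smooth embedding of $[-20,20]^3$ uniformly close to the identity, and let $|y|\le4$. We write $e[\Psi](y)$ for the remainder of $\Psi(Q)$ at $y$. It involves only the face $\{h=0\}$ of $Q$.

**Lemma 5.1.** *Let $\Psi_j=\mathrm{id}+\varepsilon_jv_j$ be such embeddings, with $\varepsilon_j\to0$, and let $g_j$ be the metrics that they induce. Assume that:*

* *$v_j\rightharpoonup v$ in $H^2$;*
* *the restrictions of $v_j$ to $\{h=0\}$ are bounded in $H^2$;*
* *$\|g_j-I\|_\infty=O(\varepsilon_j)$.*

*If $y_j\to y$, then $\varepsilon_j^{-2}e[\Psi_j](y_j)$ has a finite limit, which depends only on $v$ and $y$.*

*Proof.* The $v_j$ converge uniformly and in $W^{1,4}$. The tensors
$$\gamma_j=\varepsilon_j^{-1}(g_j-I)=\nabla v_j+\nabla v_j^t+\varepsilon_j\nabla v_j^t\nabla v_j$$
converge boundedly and in measure to $\gamma=\nabla v+\nabla v^t$.

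Put $\chi=\kappa(\cdot-y_j)$. The spectral part of $e[\Psi_j](y_j)$ is $T(g_j,\chi\circ\Psi_j)$. By Lemma 4.1 it equals
$$\begin{aligned}&T(I,\chi)+\varepsilon_j\big[T(I,d\chi(v_j))+T'(\nabla v_j+\nabla v_j^t,\chi)\big]\\&+\varepsilon_j^2\big[\tfrac12T(I,d^2\chi(v,v))+T'(\nabla v^t\nabla v,\chi)+T'(\gamma,d\chi(v))+\tfrac12T''(\gamma,\chi)\big]+o(\varepsilon_j^2).\end{aligned}$$
The volume term $\kappa(0)\int_Q(\chi\circ\Psi_j)\det\nabla\Psi_j$ has an expansion of the same kind.

With $F_j=\Psi_j|_{\{h=0\}}$, the two surface terms have the form
$$\int\Big(\mathcal A(y_j-F_j,\nabla F_j)+\mathcal B(y_j-F_j,\nabla F_j)\cdot\nabla^2F_j\Big)\,dz.$$
The matrices $\nabla F_j$ stay in a compact set of injective matrices, so we may take $\mathcal A$ and $\mathcal B$ smooth with compact support. On $\{h=0\}$, the $v_j$ converge weakly in $H^2$ and strongly in every $W^{1,q}$ with $q<\infty$. In Taylor's formula each term contains at most one factor $\nabla^2v_j$. The quadratic terms therefore converge, and the error is $O(\varepsilon_j^3)$.

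The terms of order zero and one add up to the value and the first variation of $e$ at the half-space, in the smooth direction $v_j$. They vanish by Lemma 4.2. ∎

### 5.2 Local form of the remainder

Consider the region above the graph $h=\frac12z\cdot Sz$, where $S$ is a small symmetric matrix. By Lemmas 4.1 and 4.2 and by rotation invariance, its remainder at $(0,h)$ is
$$\alpha(h)(\operatorname{tr}S)^2+\beta(h)\det S+O(|S|^3),\tag{6}$$
where $\alpha$ and $\beta$ are smooth and supported in $[-3,3]$.

For a general domain, let $\bar H(x)$ be the mean of $H$ over the intrinsic unit disc centred at $x$. Put
$$m=[\eta\otimes\alpha;\bar H^2]+[\eta\otimes\beta;K].$$
Let $R_0=12000$, and let $E(y)$ be the energy of $B(y,R_0)$.

We regard $A$ as a function on $\Sigma$ with values in $3\times3$ matrices. Given any decomposition $A=A'+\operatorname{div}_\Sigma Y$, taken entry by entry, put
$$G(y)=\int_{\Sigma\cap B(y,R_0)}\big(|\nabla A'|^2+|Y|^2\big).$$
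This quantity can be made small when $A$ contains only very low and very high frequencies.

**Proposition 5.2.** *Let $y\notin\mathcal N(4)$.*

*(i) One has $|e_\Omega(y)|\le CE(y)$.*

*(ii) For every $\delta>0$ there are $\epsilon>0$ and $C_\delta$ such that $E(y)\le\epsilon$ implies*
$$|e_\Omega(y)-m(y)|\le\delta E(y)+C_\delta G(y).$$

*Proof.* Since $e_\Omega$ is bounded, a failure of either statement gives a sequence of counterexamples with $\varepsilon_j^2:=E(y_j)\to0$. By Lemma 3.4, both $e(y_j)$ and $m(y_j)$ are sums over at most $C$ sheets of $B(y_j,4)$, and we treat one sheet at a time. If $\varepsilon_j=0$ the sheet is flat and contributes nothing.

Otherwise Lemma 3.2 and Poincaré's inequality show that, after a rigid motion, its chart has the form $\mathrm{id}+\varepsilon_jv_j$ and satisfies the hypotheses of Lemma 5.1 along a subsequence. The sheet thus contributes $O(\varepsilon_j^2)$ to $e(y_j)$, which proves (i).

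We also have $|m(y_j)|\le C\varepsilon_j^2$. In a sequence of counterexamples to (ii) we may therefore assume that $G(y_j)=o(\varepsilon_j^2)$. Write $v|_{\{h=0\}}=(v',f)$, and work on the disc $|z|<100$. There
$$\nu_j:=\frac{n_j-(0,0,1)}{\varepsilon_j}\rightharpoonup(-\nabla f,0)\ \text{ in }H^1,\qquad\frac{A_j}{\varepsilon_j}\rightharpoonup\nabla^2f\ \text{ in }L^2.$$

Let $\xi$ be a test function with $\int\xi\,dz=0$. Integrate $A=A'+\operatorname{div}Y$ against $\xi e^{-2u}\,dS$. Poincaré's inequality and an integration by parts give
$$\Big|\int A_j\,\xi\,dz\Big|\le C_\xi\,G(y_j)^{1/2}=o(\varepsilon_j).$$
Hence $S=\nabla^2f$ is constant.

The metric induced by $F_j$ is $I+O(\varepsilon_j^2)$, so $v'$ is an infinitesimal rigid motion of the plane. Formula (3) then shows that $v$ is a polynomial. We may therefore compute the limit in Lemma 5.1 with the smooth family $\mathrm{id}+\varepsilon v$. After a rigid motion, its boundary is the graph of $\frac\varepsilon2z\cdot Sz+O(\varepsilon^2)$, and $y$ lies on the vertical axis. Since $e$ vanishes to first order at half-spaces, (6) shows that the limit is
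$$\alpha(y_3)(\operatorname{tr}S)^2+\beta(y_3)\det S.\tag{7}$$

It remains to show that $\varepsilon_j^{-2}m(y_j)$ has the same limit. The functions $\bar H_j/\varepsilon_j$ converge boundedly and pointwise to $\operatorname{tr}S$, which accounts for the first term of (7). The second term of $\varepsilon_j^{-2}m(y_j)$ is
$$\int\omega_j\,n_j\cdot(\partial_1\nu_j\times\partial_2\nu_j)\,dz,$$
where $\omega_j$ denotes the kernel $\eta\otimes\beta$ evaluated along the sheet. The field $\omega_jn_j$ converges strongly in $H^1_0$ to the smooth vertical field $\eta(y'-z)\beta(y_3)(0,0,1)$, where $y=(y',y_3)$. By Wente's inequality we may replace it by this limit. The weak continuity of Jacobians then gives $\beta(y_3)\det S$.

Thus $e(y_j)-m(y_j)=o(\varepsilon_j^2)$, a contradiction. ∎

### 5.3 Recovering the heat invariant

**Proposition 5.3.** *For every domain, $\Theta_\Omega$ is bounded on $(0,\infty)$ and tends to $a_3$ as $s\to0$. Moreover*
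$$\int\alpha=\frac3{1536\pi},\qquad\int\beta=-\frac{20}{1536\pi}.$$

*Proof.* Fix $\Omega$, and apply Proposition 5.2 to $\Omega/s$ with $A'=A$ and $Y=0$. For small $s$ the thin set is empty. As $s\to0$ we have $\sup E\to0$, $\int E\le C$ and $\int G\to0$. Hence
$$\lim_{s\to0}\Theta_\Omega(s)=\Big(\int\alpha\Big)\int_\Sigma H^2+\Big(\int\beta\Big)\int_\Sigma K.\tag{8}$$
By (4), $\Theta_\Omega$ is continuous and tends to 0 at infinity, so it is bounded.

Let $\zeta$ be the spectral zeta function of $\Omega$. For $\operatorname{Re}z>3$,
$$\int_0^\infty s^{z-1}\operatorname{tr}\phi(s\sqrt{-\Delta})\,ds=\zeta(z/2)\int_0^\infty s^{z-1}\phi(s)\,ds.$$
The right side continues meromorphically, with at most a simple pole at 0, of residue $\zeta(0)\phi(0)=a_3$. By (4), the left side differs from $\int_0^1s^{z-1}\Theta_\Omega(s)\,ds$ by a meromorphic function regular at 0. Multiplying by $z$ and letting $z\to0^+$ shows that the limit (8) is $a_3$. Comparison with (1), for instance on ellipsoids, determines the two integrals. ∎

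## 6 Thin parts and concentration points

### 6.1 The measure of the thin set

**Proposition 6.1.** *For $\Omega\in\mathcal D(W)$ and every $\rho>0$,*
$$|\mathcal N(\rho)|\le C\big(1+\sup|\Theta_\Omega|\big)\rho^3.$$

*Proof.* Let $\omega\ge0$ be smooth, with integral 1 and support in the unit ball, and put $\omega_L=\omega(\cdot/L)$. Let $c=4\min_{[0,1/4]}I$. We claim that there is $C_1$ such that, for every $L\ge100$, some $C_L$ satisfies
$$\int\omega_L\,\big(e_\Omega-c\,1_{\mathcal N(1/8)}\big)\ge-\frac{C_1}L\,|\mathcal N(10)\cap B(0,2L)|-C_L\int_{\Sigma\cap B(0,C_L)}|A|^2\tag{9}$$
for all $\Omega\in\mathcal D(W)$.

Fix $L$, and suppose that $\Omega_j$ violates (9) with $C_L=j$. The left side is bounded, so the energy of $B(0,j)$ tends to 0 and all of Lemma 4.3 applies. For large $j$, the ball $B(0,L)$ must meet $\mathcal N_j(4)\cup\mathcal N_j(1/8)$, since otherwise (9) would follow from Proposition 5.2(i).

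Let $V$ be the set of points of $B(0,2L)$ at distance $<10$ from both faces of one of the limit slabs. Lemma 4.3(c) gives
$$\liminf|\mathcal N_j(10)\cap B(0,2L)|\ge|V|>0.$$
Let $N_i$ be the set of points within $1/8$ of both faces of the $i$-th slab. By Lemma 4.3(a), (c) and Fatou's lemma, the lower limit of the left side of (9) is at least
$$\sum_i\int\omega_L\,\big(e_{w_i}(h-h_i)-c\,1_{N_i}\big).$$

Each bracket is a bounded function of $h$, supported in $|h-h_i|\le2$, and is zero unless $w_i<\frac12$. Its integral in $h$ is non-negative, by (5) and the choice of $c$. Replacing $\omega_L(z,h)$ by $\omega_L(z,h_i)$ shows that the sum is at least $-C_2|V|/L$, with $C_2$ independent of $L$. This is a contradiction if $C_1>C_2$, and (9) is proved.

Now put $N(\rho)=\rho^{-3}|\mathcal N(\rho)|$. For each given domain, $N$ is bounded, because it vanishes for small $\rho$. Apply (9) to all translates of $\Omega/s$, integrate, and divide by $L^3$. We obtain
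$$8^{-3}c\,N(s/8)\le\Theta_\Omega(s)+\frac CL\,N(10s)+C_L'.$$
Take the supremum over $s$, and choose $L$ large enough to absorb the second term on the right. ∎

### 6.2 Absence of concentration

**Theorem 6.2.** *Let $\Omega_j\in\mathcal D(W)$ be isospectral domains contained in a fixed ball. Assume that the diameters of their spherical boundary components are bounded below. If the measures $\mu_j=|A|^2\,dS$ converge weakly to $\mu$, then $\mu$ has no atom.*

*Proof.* Write $\Theta$ for the common function (4). In this proof constants may also depend on $\sup|\Theta|$.

**Choice of a scale.** By a diagonal argument, choose $\rho_j\to0$ such that $\mu_j(B(p,\rho_j))\to\mu(\{p\})$ for every atom $p$. Then, for every point $p$ and every sequence $r_j\to0$,
$$\mu_j\big(B(p,r_j)\setminus B(p,\rho_j)\big)\to0.\tag{10}$$

Expand $A=\sum A_k\varphi_k$ in orthonormal eigenfunctions of $-\Delta_{\Sigma_j}$, with eigenvalues $\tau_k$. For $s>0$ put
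$$A'=\sum_{s^2\tau_k\le1}A_k\varphi_k,\qquad Y=-\sum_{s^2\tau_k>1}\tau_k^{-1}A_k\nabla\varphi_k.$$
The corresponding decomposition on $\Sigma_j/s$ satisfies
$$\int G\,dy=|B(0,R_0)|\sum_{\tau_k>0}\min\big(s^2\tau_k,\ (s^2\tau_k)^{-1}\big)|A_k|^2.$$
The integral of the right side against $ds/s$ is at most $|B(0,R_0)|\,W$. We can therefore choose $s_j\in[\rho_j^{1/2},\rho_j^{1/4}]$ for which $\int G\to0$.

From now on $\Sigma_j$, $e$, $m$, $E$ and $\mathcal N$ refer to the dilated domains $\Omega_j/s_j$. By Proposition 5.3,
$$\int e=\Theta(s_j)\to a_3.\tag{11}$$

**The remainder tends to zero uniformly.** Take any points $y_j$. By (10), a subsequence of the translates $\Omega_j/s_j-y_j$ satisfies the hypothesis of Lemma 4.3. Proposition 6.1 and Lemma 4.3(b) force the list of slabs to be empty. Hence $e(y_j)\to0$, and so
$$\sup|e|\to0.\tag{12}$$

**Removing the concentration points.** Fix $\delta>0$, and take $\epsilon\le\min(\delta,\varepsilon_0^2)$ as in Proposition 5.2(ii). Let $Z$ be the finite set of atoms of mass at least $\epsilon/2$. Let $\mathcal B_j$ be the union of the balls $B(p/s_j,2R_0)$ for $p\in Z$, and put $\Sigma_j'=\Sigma_j\setminus\mathcal B_j$.

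By (10), the energy of any fixed annulus around $p/s_j$ tends to 0. For large $j$ we also have $E\le\epsilon$ outside $\mathcal B_j$.

The set $\mathcal B_j\cup\mathcal N(4)$ has bounded measure, so by (12) the integral of $e$ over it tends to 0. On its complement we apply Proposition 5.2(ii), using $\int E\le C$. On $\mathcal N(4)\setminus\mathcal B_j$, whose measure is at most $C$, we have $|m|\le C\epsilon$. Thus
$$\int e=\int_{\mathbb R^3\setminus\mathcal B_j}m+O(\delta)+o(1),$$
where the constant in $O(\delta)$ is independent of $\delta$ and $j$.

The energy near $\partial\mathcal B_j$ tends to 0. Fubini's theorem and Proposition 5.3 therefore give
$$1536\pi\int_{\mathbb R^3\setminus\mathcal B_j}m=\int_{\Sigma_j'}(3\bar H^2-20K)+o(1).$$
By Lemma 3.2, intrinsic unit discs centred within distance 1 of $\Sigma_j'$ have area $\pi+O(\epsilon)$. Jensen's inequality and Fubini's theorem then yield
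$$\int_{\Sigma_j'}\bar H^2\le\int_{\Sigma_j'}H^2+C\epsilon+o(1).$$
Comparing these estimates with (11) and (1), we find
$$\limsup_j\int_{\Sigma_j\cap\mathcal B_j}(3|A|^2-14K)\le C\delta.\tag{13}$$

**Conclusion.** For large $j$, no spherical component of $\Sigma_j$ fits in a ball of radius $4R_0$. Apply Lemma 3.1 around $p/s_j$, with $\rho=2R_0$ and with $M$ the whole intersection. Every component of $M$ either has a boundary or is closed of positive genus, so $\chi(M)\le\ell$. Since the energy of the annulus tends to 0, we obtain
$$\limsup_j\int_{\Sigma_j\cap\mathcal B_j}K\le0.$$
The energy of $\mathcal B_j$ tends to $\mu(Z)$, so (13) gives $3\mu(Z)\le C\delta$. Letting $\delta\to0$ shows that $\mu$ has no atom. ∎

**Remark 6.3.** A round cavity contributes $-1/48$ to $a_3$. It has the wrong sign in (13), and this is the reason for the hypothesis on spherical components.

## 7 Structure of isospectral sets

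### 7.1 The compactness theorem

**Theorem 7.1.** *Let $\mathcal F$ be a set of smooth domains of $\mathbb R^3$ with the same Dirichlet spectrum. Then $\mathcal F$ is precompact if and only if there is $d>0$ such that every spherical boundary component of every member of $\mathcal F$ has diameter at least $d$.*

*In particular, $\mathcal F$ is precompact if all its members have connected boundary.*

The condition is clearly necessary. It is automatic for the outer boundary component, since the volume is fixed, and this gives the last assertion. The proof of sufficiency is split into two propositions, in which we assume that $d$ exists.

**Proposition 7.2.** *The diameter, and $\|\nabla^kA\|_\infty$ for each $k$, are bounded on $\mathcal F$.*

*Proof.* **The energy.** Consider the contribution of one boundary component to $\int(3|A|^2-14K)$. It is at least the energy of that component, unless the component is a sphere of energy less than $28\pi$. By §2.2, such a sphere has area at least $d^2/C$. The total area is fixed, so the number of these spheres is bounded.

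Formula (1) now shows that $\mathcal F\subset\mathcal D(W)$ for some $W$, and the diameters are bounded by §2.2. By Theorem 6.2, for every $\epsilon>0$ there is $r>0$ such that, for all members of $\mathcal F$, every ball of radius $r$ has energy at most $\epsilon$.

**The higher invariants.** We follow Melrose's induction. For $k\ge1$,
$$a_{2k+3}=c_k\int_\Sigma|\nabla^kA|^2+\int_\Sigma\mathcal P_k,\qquad c_k\ne0,\tag{14}$$
where each monomial of $\mathcal P_k$ has at least four factors, at most $2k-2$ derivatives in all, and at most $k-1$ derivatives on any one factor.

To see this, note that a complete contraction has an even number of indices, hence here an even number of factors. By the Codazzi and Gauss equations, $\nabla^iA$ is totally symmetric up to terms with at least three factors. Integration by parts thus reduces every quadratic term, including $\int|\nabla^kA|^2$, to $\pm\int H\Delta_\Sigma^kH$ modulo terms with at least four factors. Further integrations by parts distribute the derivatives as stated.

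To see that $c_k\neq0$, evaluate (14) on the product of a plane domain with a circle, and use the planar result quoted in §2.2.

**The first derivative.** For $k=1$, (14) gives $\int|\nabla A|^2\le C+C\int|A|^4$. We absorb the last term as in [KS]. Apply the Sobolev inequality of §2.2 to $\xi^2|A|^2$, for cut-off functions $\xi$ adapted to a cover by balls of radius $r$ with bounded overlap. The Cauchy–Schwarz inequality and summation give
$$\int|A|^4\le C\epsilon\int\big(|\nabla A|^2+|A|^4\big)+Cr^{-2}.$$
Choosing $\epsilon$ small bounds $\|\nabla A\|_2$ and $\|A\|_4$.

Now $\int|Hu|\le C\|u\|_{4/3}\le C\|u\|_1^{1/2}\|u\|_2^{1/2}$. The Sobolev inequality therefore takes the uniform form $\|u\|_2\le C(\|\nabla u\|_1+\|u\|_1)$. Its usual consequences hold uniformly on $\mathcal F$:
$$H^1\subset L^q\ \ (q<\infty),\qquad W^{1,4}\subset L^\infty,\qquad\|u\|_4^2\le C\|u\|_2\|u\|_{H^1}.$$

**Induction.** Let $k\ge2$, and suppose that $A$ is bounded in $H^{k-1}$. Then its derivatives of order at most $k-2$ are bounded in every $L^q$ with $q<\infty$. A monomial of $\mathcal P_k$ has at most two factors of order $k-1$. Hence (14) gives
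$$\|\nabla^kA\|_2^2\le C\big(1+\|\nabla^{k-1}A\|_4^2\big)\le C\big(1+\|\nabla^kA\|_2\big).$$
So $A$ is bounded in every $H^k$, and therefore in every $C^k$. ∎

**Proposition 7.3.** *There is $t_0>0$ such that, for every $\Omega\in\mathcal F$, the map $(x,t)\mapsto x+tn(x)$ embeds $\Sigma\times[0,3t_0]$ in $\overline\Omega$.*

*Proof.* The curvature is bounded, so focal points stay at a fixed distance from the boundary. If the statement failed, there would be balls in $\Omega_j\in\mathcal F$, of radii $t_j\to0$, touching $\Sigma_j$ at two distinct points. Bounded curvature keeps the intrinsic distance between these points bounded below.

Translate the centre of the ball to the origin and dilate by $1/(2t_j)$. The energy of every compact set then tends to 0, and the origin lies in $\mathcal N_j(1)$ for large $j$. By Lemma 4.3(c) and (b), $|\mathcal N_j(\rho)|\to\infty$ for some $\rho$ along a subsequence. This contradicts Proposition 6.1. ∎

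*End of the proof of Theorem 7.1.* Translate a sequence $\Omega_j\in\mathcal F$ into a fixed ball. The number of boundary components is bounded, since each has energy at least $8\pi$. Closed surfaces in a fixed ball, with bounded area and bounded $\nabla^kA$ for all $k$, subconverge smoothly as immersions after reparametrization [La, Br].

Along a subsequence, the collars of Proposition 7.3 are therefore parametrized by embeddings $c_j:\Sigma\times[0,3t_0]\to\overline{\Omega_j}$, with $\Sigma$ fixed, that converge smoothly to an immersion $c$. A local diffeomorphism which is a $C^1$ limit of injective maps is injective, so $c$ is injective for $0<t<3t_0$.

The regions $\overline{\Omega_j}\setminus c_j(\Sigma\times[0,t_0))$ then converge smoothly to a compact region $X_0$, bounded by the embedded surface $c(\Sigma\times\{t_0\})$. Let $X$ be obtained by attaching $\Sigma\times[0,t_0]$ to $X_0$. Define $\Phi_j$ to be $c_j$ on this collar, and the identity on the part of $X_0$ beyond $t=2t_0$. For $t_0\le t\le2t_0$, interpolate between $c_j$ and $c$ with a cut-off function.

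For large $j$, the map $\Phi_j$ is a diffeomorphism onto $\overline{\Omega_j}$. The sequence converges smoothly to an immersion, which is injective on the interior for the same reason as $c$. ∎

### 7.2 Finiteness of topological types

**Corollary 7.4.** *The smooth domains of $\mathbb R^3$ with connected boundary and a given Dirichlet spectrum fall into finitely many ambient isotopy classes.*

*Proof.* Each domain is isotopic to the region obtained by removing its collar of width $t_0$. In the proof above these regions converge smoothly as embedded regions, so they are eventually isotopic to one another. Hence there is no infinite sequence of pairwise non-isotopic domains with the given spectrum. ∎
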